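# Large Deviations and Random Hydrodynamic Limits for Multi-Species Zero-Range Processes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study symmetric zero-range processes with several species of particles on $\mathbb Z^d$. We prove a large deviation principle with matching bounds, for any number of species and in any dimension, without using uniqueness for the skeleton equation. We then use both bounds to show that the law of large numbers can fail. There is a reversible three-species process on $\mathbb Z$, with product invariant measures and with rates at bounded distance from those of independent walkers, whose diffusive rescaling from a domain wall converges to each of several solutions of the hydrodynamic equation with positive probability.

## 1. Introduction & Main Results

In the zero-range process with $m\ge1$ species, each site $x\in\mathbb Z^d$ carries a vector $\eta(x)\in\mathbb N^m$, and a particle of species $i$ jumps from $x$ to each neighbour at rate $\lambda_i(\eta(x))$. Writing $e_i^x$ for one particle of species $i$ at $x$, the generator is
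$$LF(\eta)=\sum_{i=1}^m\sum_x\sum_{y\sim x}\lambda_i(\eta(x))\big(F(\eta-e_i^x+e_i^y)-F(\eta)\big).\tag{1.1}$$
When the process has product invariant measures, the empirical density
$$\pi^N_t=N^{-d}\sum_x\eta_{N^2t}(x)\,\delta_{x/N}$$
is expected to converge to a deterministic solution of the cross-diffusion system
$$\partial_t\rho_i=\Delta\varphi_i(\rho),\qquad 1\le i\le m.\tag{1.2}$$
Its large deviations should be described by the skeleton equation
$$\partial_t\rho_i=\Delta\varphi_i(\rho)-\nabla\cdot\big(\varphi_i^{1/2}(\rho)g_i\big),\qquad g\in L^2_{t,x}.\tag{1.3}$$

For one species the law of large numbers is classical. Large deviation bounds were obtained in [BKL95, KL99] by the method of [KOV89]. They were shown to match by Fehrman and Gess [FG23] on the torus, and by Fehrman, Gess and Heydecker [FGH25] in the whole space. More recent work treats degenerate diffusion [GH26] and pathologies of the KMP process [Hey26], again with one conserved quantity.

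For several species, the law of large numbers is known for as long as (1.2) has a smooth solution [GS03, DSZ17]. Matching bounds are known for coloured exclusion processes [QRV99], where the system is triangular. For the lattice gases of [QY98], which lead to the Navier–Stokes equations, the lower bound is restricted. We ask two questions about genuinely coupled zero-range processes: do the large deviation bounds match, and does the law of large numbers extend beyond smooth solutions? The answers are yes and no.

The difficulty in the first question is the lower bound. In [FG23, FGH25] it rests on uniqueness for (1.3), proved by an $L^1$ theory for scalar equations. We shall see that for systems uniqueness is false, even with $g=0$. We therefore regularise the density and its current instead of the control. The action is not convex, but it is dominated by a convex functional, and this is enough to pass to the limit. This idea comes from Quastel, Rezakhanlou and Varadhan [QRV99]. The same approximation gives a relative entropy identity in the spirit of [Daf79, Yau91], and hence uniqueness whenever a smooth solution exists.

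For the second question, non-uniqueness for (1.2) is not enough, since the particle system might select one solution. We construct rates for which a step initial condition has several self-similar solutions, each of which is stable under zooming out. The two large deviation bounds then work together. By the lower bound, the system is close to any chosen solution at scale $N_0$ with probability $e^{-o(N_0)}$. By the upper bound and stability, the probability that it gets there and leaves at some larger scale is $O(e^{-cN_0})$. For large $N_0$ the first probability exceeds the second.

This is a form of the lock-in familiar from urn models and stochastic approximation [HLS80, Ben99]. Seeking non-uniqueness among self-similar solutions is also a known strategy [JS15], as is fitting the coefficients of a system to prescribed solutions [SJ95]. Multiple similarity solutions have been reported for two-phase ternary alloys [MHMK97]. Here the equation must come from a zero-range process, and all the solutions must be stable.

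*Hypotheses on the jump rates.* Throughout, $0<c\le C<\infty$ denote constants which may change from line to line.

**(A1)** There is $W:\mathbb N^m\to(0,\infty)$ such that $\lambda_i(k)=W(k-e_i)/W(k)$ whenever $k_i\ge1$.

**(A2)** $ck_i\le\lambda_i(k)\le Ck_i$ for all $i$ and $k$.

Condition (A1) is the usual condition for reversible product measures [GS03]. By (A2), $Z(z)=\sum_kW(k)z^k$ is entire. For $z\in[0,\infty)^m$, let $R(z)$ be the mean of the law $W(k)z^k/Z(z)$. The map $R$ is invertible (Lemma 2.1), and we set $\varphi=R^{-1}$. We write $\nu_\rho$ for the law in this family with mean $\rho$, and $\chi(\rho)$ for its covariance matrix. Our last hypothesis is uniform ellipticity.

**(A3)** $c\operatorname{diag}(\rho)\le\chi(\rho)\le C\operatorname{diag}(\rho)$ for all $\rho$.

No monotonicity is assumed. For $m=1$ we have $\chi=\varphi/\varphi'$, and the hypotheses of [FGH25] imply (A1–3).

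A *profile* is an almost everywhere continuous function $\gamma$ from $\mathbb R^d$ to a compact subset of $(0,\infty)^m$ which is locally constant outside a compact set. In dimension one it may take different values near $\pm\infty$. We put $\nu^N_\gamma=\bigotimes_x\nu_{\gamma(x/N)}$, and
$$S(\rho|\sigma)=\sum_i\rho_i\log\frac{\varphi_i(\rho)}{\varphi_i(\sigma)}-\log\frac{Z(\varphi(\rho))}{Z(\varphi(\sigma))},\qquad \mathcal H(\rho|\sigma)=\int_{\mathbb R^d}S(\rho(x)|\sigma(x))\,dx.$$
The path spaces $\mathbb D_T$ are defined in Section 2.

**Definition 1.1 (Rate Function).** Let $\mathcal A_T$ be the set of continuous paths in $\mathbb D_T$ which have a density $\rho_t$ at every time and satisfy
$$\sup_{t\le T}\mathcal H(\rho_t|\gamma)+\int_0^T\|\nabla\varphi^{1/2}(\rho_t)\|_{L^2}^2\,dt<\infty .$$
For $\rho\in\mathcal A_T$, set
$$\mathcal I(\rho)=\mathcal H(\rho_0|\gamma)+\tfrac14\inf\big\{\|g\|^2_{L^2_{t,x}}:\ (1.3)\text{ holds in distributions}\big\},$$
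and set $\mathcal I=\infty$ outside $\mathcal A_T$.

**Theorem 1.2.** *Let $d,m\ge1$, assume (A1–3), and start the process from $\nu_\gamma^N$ for a profile $\gamma$. Then $\mathcal I$ has compact level sets, and for every open $\mathcal U$ and closed $\mathcal F$ in $\mathbb D_T$,*
$$\liminf_NN^{-d}\log\mathbb P(\pi^N\in\mathcal U)\ge-\inf_{\mathcal U}\mathcal I,\qquad \limsup_NN^{-d}\log\mathbb P(\pi^N\in\mathcal F)\le-\inf_{\mathcal F}\mathcal I .$$

The case $m=1$ with constant $\gamma$ covers the setting of [FGH25]. The factor $\frac14$ corresponds to the normalisation (1.1).

For the second result, let $d=1$ and consider the domain wall
$$\gamma=\rho_-1_{(-\infty,0)}+\rho_+1_{[0,\infty)}.\tag{1.4}$$
Now $\nu^N_\gamma$ does not depend on $N$, so all the $\pi^N$ are rescalings of a single process.

**Theorem 1.3.** *Let $d=1$, $m=3$ and $n\ge2$. There are rates satisfying (A1–3) and $\sup_{i,k}|\lambda_i(k)-k_i|<\infty$, and a nonempty open set of pairs $(\rho_-,\rho_+)$, for which the following holds. Equation (1.2) has $n$ distinct bounded self-similar solutions $\sigma^1,\dots,\sigma^n$ with initial datum (1.4), smooth for $t>0$, and the process started from $\nu_\gamma^N$ satisfies*
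$$\mathbb P\big(\pi^N\to\sigma^j\text{ in }\mathbb D_\infty\text{ as }N\to\infty\big)>0\qquad\text{for each }j=1,\dots,n.$$
*In particular, no subsequence of $\pi^N$ converges in law to a deterministic limit.*

Microscopic noise thus survives the hydrodynamic limit. This is called spontaneous stochasticity in the theory of turbulence; see [BGK98, BMEG24]. We know of no earlier example for a reversible, translation-invariant lattice gas with a uniformly parabolic hydrodynamic equation. We do not claim that the $n$ probabilities sum to one. We also leave open whether the phenomenon occurs with two species, or from smooth initial data.

The paper has two parts. Sections 2–6 prove Theorem 1.2, with the probabilistic estimates in Sections 3–4 and the analysis of (1.3) in Section 5. Section 7 constructs the rates of Theorem 1.3, and Section 8 completes its proof.

## 2. Preliminaries

### 2.1. The Equilibrium Measures

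Square roots, exponentials and logarithms of vectors are taken componentwise.

**Lemma 2.1.** *The map $R$ is a diffeomorphism of $[0,\infty)^m$, smooth up to the boundary. We have $\mathbb E_{\nu_\rho}\lambda_i=\varphi_i(\rho)$, and $\varphi_i(\rho)/\rho_i$ is smooth with values in $[c,C]$. The map $\rho^{1/2}\mapsto\varphi^{1/2}(\rho)$ and its inverse are smooth with bounded first derivatives. Finally,*
$$S(\rho|\sigma)\asymp\sum_i\big(\rho_i\log(\rho_i/\sigma_i)-\rho_i+\sigma_i\big).$$

*Proof.* By (A1), $\sum_k\lambda_i(k)W(k)z^k=z_iZ(z)$. Hence (A2) shows that $R_i(z)/z_i=\partial_i\log Z(z)$ is bounded above and below. So $R$ maps each open face of the orthant, including its interior, properly into itself. On such a face it is the gradient of a function of the variables $\log z_i$ with positive definite Hessian. It is therefore an injective local diffeomorphism, and it is onto by properness.

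At a boundary point $DR$ is block triangular. Its diagonal blocks are $\operatorname{diag}(\partial_i\log Z)$ for the vanishing coordinates and $\chi\operatorname{diag}(1/z_i)$ for the others, and both are invertible. This proves the smoothness assertions.

The Jacobian of $z^{1/2}\mapsto R^{1/2}(z)$ is $\operatorname{diag}(\rho)^{-1/2}\chi\operatorname{diag}(z)^{-1/2}$, which is bounded with bounded inverse by (A3). Lastly, $S(\cdot|\sigma)$ has gradient $\log\varphi(\cdot)-\log\varphi(\sigma)$ and Hessian $\chi^{-1}\asymp\operatorname{diag}(1/\rho)$. Taylor's formula gives the final claim. ∎

In particular, for $\sigma$ in a compact subset of $(0,\infty)^m$ and all $\rho$,
$$c|\rho^{1/2}-\sigma^{1/2}|^2+c\min\{|\rho-\sigma|,|\rho-\sigma|^2\}\le S(\rho|\sigma)\le C|\rho-\sigma|^2,\tag{2.1}$$
$$|\varphi(\rho)-\varphi(\sigma)-D\varphi(\sigma)(\rho-\sigma)|\le CS(\rho|\sigma).\tag{2.2}$$
A bound on $\mathcal H(\rho|\gamma)$ therefore bounds $\rho-\gamma$ in $L^1+L^2$, and bounds the mass of $\rho$ in every unit cube.

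We fix a smooth profile $\bar\gamma$ which equals $\gamma$ outside a compact set. Replacing $\gamma$ by $\bar\gamma$ does not change $\mathcal A_T$. We also fix a smooth, even, compactly supported, nonnegative mollifier $\kappa_\epsilon$ on $\mathbb R^d$.

### 2.2. Path Spaces and the Infinite System

We equip $m$-tuples of nonnegative, locally finite measures on $\mathbb R^d$ with the vague topology. Let $\mathbb D_T$ and $\mathbb D_\infty$ be the corresponding Skorokhod spaces on $[0,T]$ and $[0,\infty)$. Absolutely continuous measures are identified with their densities.

By the process on $\mathbb Z^d$ we mean any weak limit point, as $L\to\infty$, of the processes in the boxes $[-L,L]^d$ with outgoing jumps suppressed. Limit points exist by the moment bounds below, which are uniform in $L$. For the rates of [FGH25] this is the usual process [And82].

Choose $L_N\ge N^2$ so that the laws of $\pi^N$ in the box and on $\mathbb Z^d$ are within Prokhorov distance $e^{-N^{d+1}}$. The two sequences are then exponentially equivalent, so it suffices to prove Theorem 1.2 in these boxes [DZ98, Theorem 4.2.13]. We work there until the end of Section 6. We write $\eta^N_t=\eta_{N^2t}$ and denote its law on $[0,T]$ by $P_N$.

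### 2.3. Tilted Processes

A *field* is a tuple $E=(E_i)$ with $E_i\in C_c^\infty([0,T]\times\mathbb R^d;\mathbb R^d)$. Let $E_i^N(t,x,y)$ be the line integral of $E_i(t,\cdot)$ from $x/N$ to $y/N$. For a profile $\sigma$ equal to $\gamma$ outside a compact set, let $P_N^{\sigma,E}$ be the law of the process with initial law $\nu^N_\sigma$ and jump rates $N^2\lambda_i(\eta(x))e^{E^N_i(t,x,y)}$.

Girsanov's formula gives $dP_N^{\sigma,E+F}/dP_N^{\sigma,E}=\exp(X^F-A^{E,F})$. Here $X^F$ is the sum of $F_i^N(t,x,y)$ over all jumps, and
$$\begin{aligned}A^{E,F}&=\int_0^T\sum_{i,x}\lambda_i(\eta^N_t(x))\,N^2\sum_{y\sim x}e^{E_i^N}(e^{F^N_i}-1)\,dt\\&=\int_0^T\sum_{i,x}\lambda_i(\eta^N_t(x))\big(\nabla\cdot F_i+|F_i|^2+2E_i\cdot F_i+o(1)\big)(t,x/N)\,dt .\end{aligned}\tag{2.3}$$
The error is uniform and is supported in a fixed compact set. For a gradient field,
$$N^{-d}X^{\nabla G}=\langle\pi_T^N,G_T\rangle-\langle\pi_0^N,G_0\rangle-\int_0^T\langle\pi^N_t,\partial_tG_t\rangle\,dt.\tag{2.4}$$

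Put $\bar E=\frac12\nabla\log\varphi(\bar\gamma)$ and $\bar P_N=P_N^{\bar\gamma,\bar E}$. By (A1), $\bar P_N$ is stationary and reversible. Let $H$ denote relative entropy. We call a sequence of laws $Q_N$ *admissible* if $H(Q_N|\bar P_N)=O(N^d)$.

**Lemma 2.2.**

*(a) Each sequence $P_N^{\sigma,E}$ is admissible, and so is any sequence with $H(Q_N|P_N)=O(N^d)$.*

*(b) The laws of $\pi^N$ under $P_N$ are exponentially tight. Under an admissible sequence they are tight, and their limit points are supported on continuous paths.*

*(c) For admissible $Q_N$ and compact $K$,*
$$\lim_{n\to\infty}\sup_{N,t}\mathbb E_{Q_N}\Big[N^{-d}\sum_{x\in NK}|\eta^N_t(x)|\,1_{|\eta^N_t(x)|>n}\Big]=0 .$$

*Proof.* Since $Z$ is entire, Jensen's inequality and stationarity give, for every $a>0$,
$$\mathbb E_{\bar P_N}\exp\Big(\frac a{t-s}\int_s^t\sum_{x\in NK}|\eta^N_r(x)|\,dr\Big)\le e^{C(a,K)N^d}.\tag{2.5}$$
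So $A^{\bar E,F}$ has all exponential moments of order $e^{CN^d}$. The same holds for $X^F$, because Cauchy–Schwarz gives $\mathbb E_{\bar P_N}e^{X^F}\le(\mathbb E_{\bar P_N}\exp A^{\bar E,2F})^{1/2}$. It also holds for the logarithm of the initial density. Hence
$$\mathbb E_{\bar P_N}\big[(dP_N^{\sigma,E}/d\bar P_N)^2\big]\le e^{CN^d}.\tag{2.6}$$
With the entropy inequality, this proves (a).

For (b), take $G\in C_c^\infty(\mathbb R^d;\mathbb R^m)$ and $a,\delta>0$. Suppose that $\langle\pi^N_t-\pi^N_s,G\rangle>\delta$ for some $t\in[s,s+\tau]$. Then either the exponential martingale for the field $a\nabla G$, started at time $s$, exceeds $e^{a\delta N^d/2}$, or its compensator exceeds $a\delta N^d/2$. For $\tau$ small depending on $a$, Doob's inequality and (2.5) bound the $\bar P_N$-probability of these events by $2e^{(C-a\delta/2)N^d}$, with $C$ independent of $a$.

Together with the exponential moments of the initial local mass, this is the standard criterion for exponential tightness with continuous limits [FK06, Chapter 4]. It transfers to $P_N$ by (2.6), and gives the claim for admissible sequences by the entropy inequality.

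For (c), apply the entropy inequality at time $t$ to $a$ times the sum. Let $n\to\infty$ and then $a\to\infty$. ∎

## 3. Local Equilibrium in Infinite Volume

The following proposition contains the one-block and two-block estimates of [GPV88]. As in [FGH25], we average over translations in a bounded macroscopic region.

**Proposition 3.1.** *Let $Q_N$ be admissible. Suppose that $\pi^N$ converges in law to a possibly random path $\rho$ which has a density at all times. Then, for $G\in C_c([0,T]\times\mathbb R^d)$,*
$$N^{-d}\int_0^T\sum_xG(t,x/N)\lambda_i(\eta_t^N(x))\,dt\longrightarrow\int_0^T\!\!\int G\,\varphi_i(\rho)$$
*in law, jointly with $\pi^N$. The expectations also converge.*

*Proof.* *Step 1: The Dirichlet form.* For a law $\mu$ on configurations, define
$$\mu^{i,x}(\eta)=\lambda_i(\eta(x)+e_i)\mu(\eta+e_i^x),\qquad \mathfrak d^i_{x,y}(\mu)=\sum_\eta\Big(\sqrt{\mu^{i,x}(\eta)}-\sqrt{\mu^{i,y}(\eta)}\Big)^2 .$$
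This is a squared Hellinger distance. It is convex in $\mu$, it decreases on taking a marginal containing $x$ and $y$, and its square root satisfies the triangle inequality in $(x,y)$. Let $\mathfrak d$ be its sum over species and nearest-neighbour edges.

Let $\mu_N$ be the time average of the marginals of $Q_N$. The generator $\bar L_N$ of $\bar P_N$ is self-adjoint, so the Feynman–Kac formula gives $\mathbb E_{\bar P_N}\exp(-\int_0^T(\bar L_Nu/u)\,dt)\le1$ for positive $u$. Apply the entropy inequality and optimise over $u$ [KL99, Appendix 1]. This bounds the Dirichlet form of $\bar L_N$ at $(d\mu_N/d\nu^N_{\bar\gamma})^{1/2}$ by $CN^d$.

That form is $N^2\mathfrak d(\mu_N)$ with the two square roots multiplied by $e^{\pm\bar E_i^N/2}$. These factors are $1+O(1/N)$, and they equal $1$ outside a compact set. By Lemma 2.2(c),
$$\mathfrak d(\mu_N)\le CN^{d-2}.\tag{3.1}$$

*Step 2: Two distant neighbourhoods.* Fix a cube $K$ containing the spatial support of $G$. Sample independently $\eta$ from $\mu_N$, a uniform site $x\in NK$, and a displacement $y-x$ with law proportional to $\kappa_\epsilon(\cdot/N)$. Let $\mu$ be any limit law of $(\eta(x+\cdot),\eta(y+\cdot))$ as $N\to\infty$ and then $\epsilon\to0$. It is a law on configurations on two copies of $\mathbb Z^d$.

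Join $0$ to a vector $u$ by a shortest lattice path and sum over translates of this path. The triangle inequality gives $\sum_{x'}\mathfrak d^i_{x',x'+u}(\mu_N)\le|u|_1^2\,\mathfrak d(\mu_N)$. By (3.1), the average of $\mathfrak d^i_{x',x'+u}(\mu_N)$ over $O(N^d)$ consecutive sites $x'$ filling a macroscopic cube is at most $C|u|_1^2/N^2$.

Fixed neighbourhoods of $x$ and $y$ are disjoint with probability tending to one. Convexity and Fatou's lemma therefore give $\mathfrak d^i_{a,b}(\mu_A)=0$ for every finite marginal $\mu_A$ and all $a,b\in A$, including sites in different copies. By (A1), $\mu_A(\eta)/\prod_{a\in A}W(\eta(a))$ depends only on the total number of particles of each species.

Thus $\mu$ is exchangeable. Let $p$ be its random de Finetti measure and put $f=p/W$. By the same invariance,
$$f(k+e_i)f(l)-f(k)f(l+e_i)$$
is orthogonal to every polynomial in the values of $p$. It is itself such a polynomial, so it vanishes almost surely. Choosing $l$ with $f(l)>0$ shows that $f(k)=f(0)z^k$ for some $z$. Hence $\mu$ is a mixture of product measures with marginals $\nu_\rho$.

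*Step 3: Conclusion.* Let $\bar\eta^\ell$ and $\bar\lambda^\ell$ denote averages over boxes of side $\ell$. Under the product measure with density $\rho$, the expectation of
$$|\bar\lambda^\ell(x)-\varphi(\bar\eta^\ell(x))|+|\bar\eta^\ell(x)-\bar\eta^\ell(y)|\tag{3.2}$$
is at most $C(1+|\rho|)$, and it tends to zero as $\ell\to\infty$, locally uniformly in $\rho$. By Step 2 and the uniform integrability in Lemma 2.2(c), the expectation of (3.2) under our sampling vanishes as $N\to\infty$, $\epsilon\to0$ and $\ell\to\infty$, in this order.

Averaging over $y$ shows that $\bar\eta^\ell(x)-(\kappa_\epsilon*\pi^N)(x/N)$ vanishes in mean in the same limit. The functions $G$ and $\varphi$ are continuous, and $\varphi$ has linear growth. We may therefore replace the left side in the statement by $\int\!\!\int G\varphi_i(\kappa_\epsilon*\pi^N_t)$, with an error which vanishes in $L^1(Q_N)$.

This functional is continuous on $\mathbb D_T$. At the path $\rho$ it tends to $\int\!\!\int G\varphi_i(\rho)$ as $\epsilon\to0$. The expectations converge by Lemma 2.2(c). ∎

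## 4. Finiteness of Entropy Dissipation and the Upper Bound

**Proposition 4.1.** *Suppose that, along a subsequence, $\pi^N$ converges to a fixed path $\rho$ in $Q_N$-probability and $N^{-d}H(Q_N|P_N)\to h<\infty$. Then $\mathcal I(\rho)\le h$.*

*Proof.* By Lemma 2.2, $Q_N$ is admissible and $\rho$ is continuous. For $\theta\in C_c(\mathbb R^d;\mathbb R^m)$ and a profile $\sigma$, let
$$\Lambda_\sigma(\theta)=\int\log\frac{Z(\varphi(\sigma)e^\theta)}{Z(\varphi(\sigma))}\,dx.$$
This is the limiting logarithmic moment generating function of $\pi^N$ under $\nu_\sigma^N$. Its Legendre transform is $\mathcal H(\cdot|\sigma)$, extended by $+\infty$ to measures without a density. The entropy inequality at time $t$ gives $\langle\rho_t,\theta\rangle-\Lambda_{\bar\gamma}(\theta)\le C$. Hence $\rho_t$ has a density and $\sup_t\mathcal H(\rho_t|\bar\gamma)\le C$.

Under time reversal $X^F$ changes sign, while $A^{\bar E,F}$ does not, apart from the reversal of $F$ itself. Since $\bar P_N$ is reversible, both variables $\exp(\pm X^F-A^{\bar E,F})$ have mean one. By Cauchy–Schwarz, $\mathbb E_{\bar P_N}\exp(-A^{\bar E,F})\le1$. The entropy inequality, (2.3) and Proposition 3.1 now give
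$$-\sum_i\int_0^T\!\!\int\varphi_i(\rho)\big(\nabla\cdot F_i+2|F_i|^2\big)\le C$$
for every field $F$, where we used $2\bar E_i\cdot F_i\le|\bar E_i|^2+|F_i|^2$. By the Riesz theorem, $\nabla\varphi_i(\rho)=\varphi_i^{1/2}(\rho)u_i$ with $u_i\in L^2_{t,x}$. Differentiating $(\varphi_i(\rho)+\delta)^{1/2}$ and letting $\delta\to0$ shows that $\nabla\varphi_i^{1/2}(\rho)\in L^2_{t,x}$. Thus $\rho\in\mathcal A_T$.

Finally, apply the entropy inequality with respect to $P_N$ to $N^d\langle\pi_0^N,\theta\rangle+X^{\nabla G}-A^{0,\nabla G}$. By (2.3), (2.4) and Proposition 3.1,
$$h\ge\langle\rho_0,\theta\rangle-\Lambda_\gamma(\theta)+\ell(G)-\sum_i\int_0^T\!\!\int\varphi_i(\rho)|\nabla G_i|^2,$$
where
$$\ell(G)=\langle\rho_T,G_T\rangle-\langle\rho_0,G_0\rangle-\int_0^T\!\!\int\big(\rho\cdot\partial_tG+\varphi(\rho)\cdot\Delta G\big).$$
Optimise over $\theta$ and $G$. The Riesz theorem gives $g$ with $\ell(G)=\sum_i\int\!\!\int\varphi_i^{1/2}(\rho)g_i\cdot\nabla G_i$ and $\mathcal H(\rho_0|\gamma)+\frac14\|g\|^2\le h$. The identity for $\ell$ is (1.3). ∎

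Define the lower semicontinuous function
$$\mathcal I^{\rm up}(\rho)=-\lim_{\delta\to0}\limsup_NN^{-d}\log P_N\big(\pi^N\in B(\rho,\delta)\big).$$
Apply Proposition 4.1 to $P_N$ conditioned on slowly shrinking balls, along a subsequence which attains this limit. We obtain $\mathcal I^{\rm up}\ge\mathcal I$. With exponential tightness, this proves the upper bound of Theorem 1.2.

**Corollary 4.2.** *If $H(Q_N|P_N)=O(N^d)$, then every limit law of $\pi^N$ under $Q_N$ is concentrated on $\mathcal A_T$.*

*Proof.* For any $a>0$, a compact subset of $\{\mathcal I^{\rm up}=\infty\}$ has an open neighbourhood whose $P_N$-probability is eventually at most $e^{-aN^d}$. By the entropy inequality, its $Q_N$-probability is eventually at most $C/a$. Let $a\to\infty$ and use inner regularity. ∎

## 5. Weak Solutions of the Skeleton Equation

We may always assume that a control $g_i$ vanishes on $\{\rho_i=0\}$.

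**Proposition 5.1 (Smooth Approximation).** *Let $\rho\in\mathcal A_T$ solve (1.3) with control $g$. There are smooth, strictly positive solutions $\rho^n$ of (1.3), with smooth controls $g^n$, such that $\rho^n-\bar\gamma$ and $g^n$ have compact support and:*

1. *$g^n\to g$ and $\nabla\varphi^{1/2}(\rho^n)\to\nabla\varphi^{1/2}(\rho)$ in $L^2_{t,x}$;*
2. *for every $t$, $\rho_t^n\to\rho_t$ in $L^1_{\rm loc}$ and $\mathcal H(\rho^n_t|\bar\gamma)\to\mathcal H(\rho_t|\bar\gamma)$;*
3. *$\rho^n\to\rho$ in $\mathbb D_T$, and the masses of $\rho^n_t$ in unit cubes are uniformly bounded.*

*Proof.* Define the current $j_i=\varphi_i^{1/2}(\rho)\big(g_i-2\nabla\varphi_i^{1/2}(\rho)\big)$, so that $\partial_t\rho_i+\nabla\cdot j_i=0$. Conversely, any smooth positive solution of this continuity equation solves (1.3), with the control given by the same formula. By Lemma 2.1, both $\nabla\rho_i^{1/2}$ and $v_i=j_i/\rho_i^{1/2}$ belong to $L^2_{t,x}$. Both vanish almost everywhere on $\{\rho_i=0\}$.

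*Step 1: Regularisation in space.* Set
$$\rho^\epsilon=(1-\epsilon)\kappa_\epsilon*\rho+\epsilon\bar\gamma,\qquad j^\epsilon=(1-\epsilon)\kappa_\epsilon*j.$$
This pair solves the continuity equation. By Cauchy–Schwarz,
$$\frac{|j_i^\epsilon|^2}{\rho_i^\epsilon}\le\kappa_\epsilon*|v_i|^2,\qquad |\nabla(\rho_i^\epsilon)^{1/2}|^2\le\kappa_\epsilon*|\nabla\rho_i^{1/2}|^2+\epsilon|\nabla\bar\gamma_i^{1/2}|^2 .$$
The right sides converge in $L^1_{t,x}$ and almost everywhere. Moreover, $j_i^\epsilon/(\rho_i^\epsilon)^{1/2}\to v_i$ and $\nabla(\rho_i^\epsilon)^{1/2}\to\nabla\rho_i^{1/2}$ almost everywhere. On $\{\rho_i>0\}$ this is Lebesgue differentiation, and on $\{\rho_i=0\}$ it follows from the displayed bounds. By generalised dominated convergence, both limits hold in $L^2_{t,x}$.

The ratios $\rho_i/\varphi_i(\rho)$ and the Jacobian of $\rho^{1/2}\mapsto\varphi^{1/2}(\rho)$ are bounded and continuous. Assertion 1 for $\rho^\epsilon$ follows.

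By convexity of $S$, there is a compact set $K$ such that
$$S(\rho_t^\epsilon|\bar\gamma)\le\kappa_\epsilon*\big(S(\rho_t|\bar\gamma)+C(1+|\rho_t|)1_K\big).$$
Generalised dominated convergence gives assertion 2. Assertion 3 follows from the bound on the local mass of $\rho$.

*Step 2: Compact support and regularity in time.* Fix $\epsilon$ and an integer $k>d/2+2$. Since $\rho_0-\bar\gamma\in L^1+L^2$, we have $\rho^\epsilon_0-\bar\gamma\in H^k$. We also have $j^\epsilon\in L^2_tH^k_x$, because
$$|\partial^\alpha\kappa_\epsilon*j_i|^2\le\big(|\partial^\alpha\kappa_\epsilon|*\rho_i\big)\big(|\partial^\alpha\kappa_\epsilon|*|v_i|^2\big)$$
and the first factor is bounded.

Approximate $\rho_0^\epsilon-\bar\gamma$ and $j^\epsilon$ in these spaces by smooth compactly supported functions, and define the density by integrating the continuity equation. The resulting densities converge to $\rho^\epsilon$ in $C_tH_x^{k-1}$, and in particular uniformly. Since $\rho^\epsilon$ is bounded and bounded away from zero, they are eventually positive. All the quantities in assertions 1–3 converge, those in assertion 2 uniformly in $t$. A diagonal argument concludes the proof. ∎

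For a field $E$, the equation of the tilted process is
$$\partial_t\rho_i=\Delta\varphi_i(\rho)-2\nabla\cdot(\varphi_i(\rho)E_i).\tag{5.1}$$

**Proposition 5.2 (Relative Entropy).** *Let $\rho\in\mathcal A_T$ solve (1.3). Let $\sigma$ be smooth on $[s,t]\times\mathbb R^d$, with values in a compact set $\mathcal C\subset(0,\infty)^m$, and suppose that $\sigma-\bar\gamma$ and its derivatives decay rapidly in space. Put*
$$b_i=2\varphi_i^{1/2}(\sigma)\,\nabla\big(\varphi_i(\rho)/\varphi_i(\sigma)\big)^{1/2}.$$
*Then*
$$\mathcal H(\rho_t|\sigma_t)-\mathcal H(\rho_s|\sigma_s)=\int_s^t\!\!\int\Big[\sum_i\big(g_i-2\nabla\varphi_i^{1/2}(\rho)\big)\cdot b_i-(\rho-\sigma)\cdot\partial_t\log\varphi(\sigma)\Big].\tag{5.2}$$
*If $\rho$ and $\sigma$ both solve (5.1) with the same field, then at almost every time*
$$\frac d{dt}\mathcal H(\rho_t|\sigma_t)\le C(\mathcal C)\,\|\partial_t\sigma_t\|_\infty\,\mathcal H(\rho_t|\sigma_t)-\|b_t\|_{L^2}^2 .\tag{5.3}$$

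*Proof.* For the paths $\rho^n$ of Proposition 5.1, (5.2) is the chain rule followed by an integration by parts. The difference $S(\rho|\sigma)-S(\rho|\bar\gamma)$ is affine in $\rho$ with rapidly decaying coefficients, and $b_i=2\nabla\varphi_i^{1/2}(\rho)-\varphi_i^{1/2}(\rho)\nabla\log\varphi_i(\sigma)$. Every term therefore passes to the limit.

For (5.3), write $z=\varphi(\rho)$, $\bar z=\varphi(\sigma)$ and $u_i=2E_i-\nabla\log\bar z_i$. Then
$$g_i-2\nabla z_i^{1/2}=z_i^{1/2}u_i-b_i,\qquad \partial_t\sigma_i=-\nabla\cdot(\bar z_iu_i).$$
Since $z_i^{1/2}b_i=\bar z_i\nabla(z_i/\bar z_i)$, an integration by parts gives
$$\int z_i^{1/2}u_i\cdot b_i=\int\frac{\partial_t\sigma_i}{\bar z_i}\,(z_i-\bar z_i).$$
The matrix $D\log\varphi=\chi^{-1}$ is symmetric, so
$$(\rho-\sigma)\cdot\partial_t\log\bar z=\sum_i\frac{\partial_t\sigma_i}{\bar z_i}\,D\varphi_i(\sigma)(\rho-\sigma).$$
The difference of these two expressions is bounded by (2.2). ∎

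## 6. The Matching Lower Bound

First let $\sigma$ be one of the smooth paths of Proposition 5.1, with control $g$. It solves (5.1) with the field $E_i=g_i/(2\varphi_i^{1/2}(\sigma))$. Let $Q_N=P_N^{\sigma_0,E}$, which is admissible. Girsanov's formula gives
$$H(Q_N|P_N)=\sum_xS(\sigma_0|\gamma)(x/N)+\mathbb E_{Q_N}\int_0^T\sum_{i,x}\lambda_i(\eta_t^N(x))\big(|E_i|^2+o(1)\big)(t,x/N)\,dt,\tag{6.1}$$
with a uniform, compactly supported error. This is $O(N^d)$ by Lemma 2.2(c).

By Corollary 4.2, any limit $\rho$ of $\pi^N$ belongs almost surely to $\mathcal A_T$, and $\rho_0=\sigma_0$. For a test function $G$, the generator applied to $\langle\pi^N,G\rangle$ equals
$$N^{-d}\sum_{i,x}\lambda_i(\eta(x))\big(\Delta G_i+2E_i\cdot\nabla G_i+o(1)\big),$$
and the associated martingale has variance $O(N^{-d})$. By Proposition 3.1, $\rho$ solves (5.1). Inequality (5.3) and Gronwall's lemma now give $\rho=\sigma$.

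Thus $\pi^N\to\sigma$ in $Q_N$-probability, and Proposition 3.1 shows that (6.1), divided by $N^d$, converges to $\mathcal H(\sigma_0|\gamma)+\frac14\|g\|^2$. For open $\mathcal U\ni\sigma$, the entropy inequality
$$\log P_N(\pi^N\in\mathcal U)\ge-\frac{H(Q_N|P_N)+\log2}{Q_N(\pi^N\in\mathcal U)}$$
yields
$$\liminf_NN^{-d}\log P_N(\pi^N\in\mathcal U)\ge-\mathcal H(\sigma_0|\gamma)-\tfrac14\|g\|^2 .$$

By Proposition 5.1, this bound extends to every $\rho\in\mathcal U\cap\mathcal A_T$ and every control for $\rho$. This is the lower bound. It implies that $\mathcal I=\mathcal I^{\rm up}$, so $\mathcal I$ is lower semicontinuous. Its level sets are compact by exponential tightness. Theorem 1.2 is proved. ∎

## 7. Self-Similar Solutions

From now on $d=1$. With $y=x/(2\sqrt t)$, the function $\sigma(t,x)=R(z(y))$ solves (1.2) if and only if
$$z''+2y\,(R(z))'=0.\tag{7.1}$$

**Definition 7.1.** Such a solution is *coercive* if:

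- the range of $\sigma$ has compact closure $\mathcal C\subset(0,\infty)^m$;
- $z$ is smooth and its derivatives have Gaussian decay;
- there is a constant positive diagonal matrix $w$ such that $\xi\cdot wD\varphi(\rho)\xi>0$ for all $\rho\in\mathcal C$ and $\xi\ne0$.

Since $w$ is symmetric, the last condition is equivalent to the positivity of $wDR$ along the closure of the range of $z$.

**Theorem 7.2.** *For every $n$ there are three-species rates satisfying (A1–3) and $\sup_{i,k}|\lambda_i(k)-k_i|<\infty$, such that (1.2) has $n$ distinct coercive solutions with datum (1.4) for all $(\rho_-,\rho_+)$ in a nonempty open set.*

The mechanism is as follows. Thermodynamics makes the density a monotone function of $\log z$, whereas the usual uniqueness proof needs a monotone function of $z$. These conditions differ greatly when the ratio $z_1/z_2$ varies widely. Species $0$ will be so abundant that it nearly solves the heat equation. It then tells the other two species the value of $y$.

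*Proof.* *Step 1: A triangular system with $n$ solutions.* Write $\mathcal Lk=k''+2yk'$. Fix a smooth, nonzero $\beta_2\ge0$ supported in $[1,2]$, and define
$$k_2(y)=\int_{-\infty}^ye^{-u^2}\Big(c_0+\int_{-\infty}^u2se^{s^2}\beta_2'(s)\,ds\Big)du .$$
Then $\mathcal Lk_2=2y\beta_2'$. Moreover $k_2(+\infty)=\sqrt\pi\,c_0-\int h'\beta_2$, where for $s>0$
$$h(s)=2se^{s^2}\int_s^\infty e^{-u^2}du=\int_0^\infty e^{-r-r^2/(4s^2)}\,dr .$$
Since $h'>0$, there is $c_0>0$ for which $k_2(\pm\infty)=0$. With this choice $k_2>0$ on $(-\infty,1]$. Put $\beta_1(y)=\beta_2(-y)$ and $k_1(y)=k_2(-y)$, so that $\mathcal Lk_1=2y\beta_1'$.

For $\delta>0$, let
$$\omega^1=(1,-\delta),\qquad\omega^2=(-\delta,1),\qquad v=-k_1\omega^1-k_2\omega^2 .$$
Choose a smooth $\bar u:\mathbb R\to(0,\infty)^2$ which equals $(1,\delta^2)$ on $[-2,-1]$, equals $(\delta^2,1)$ on $[1,2]$, and equals $(1,1)$ for $|y|\le\frac12$ and for $|y|\ge3$. On $[-2,-1]$,
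$$\sum_{i=1}^2\frac{\omega^1_iv_i}{\bar u_i}=(\delta+\delta^{-1})k_2-2k_1 .$$
Fix $\delta$ so small that this is positive. By symmetry, the corresponding sum for $\omega^2$ is positive on $[1,2]$.

It follows that, for small $\epsilon>0$,
$$\omega^\alpha\cdot\big(\log(\bar u+\epsilon v)-\log\bar u\big)\in[c\epsilon,C\epsilon]\quad\text{on }\operatorname{supp}\beta_\alpha,\qquad\alpha=1,2.$$
Choose small $\epsilon_1<\dots<\epsilon_n$ for which these intervals are disjoint, and put $u^j=\bar u+\epsilon_jv$. Let $f$ be a smooth convex function with $f'=\epsilon_j$ on a neighbourhood of the $j$-th interval.

Define $B:\mathbb R\to\mathbb R^2$ by $B'=-\mathcal L\bar u/(2y)$ and $B(0)=0$. It is smooth and is locally constant for $|y|\ge3$. For $\vartheta\in\mathbb R^2$, set
$$\tilde p(y,\vartheta)=B(y)\cdot\vartheta+\sum_{\alpha=1}^2\beta_\alpha(y)\,f\big(\omega^\alpha\cdot(\vartheta-\log\bar u(y))\big).$$
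This function is convex in $\vartheta$. Near the graph of $\log u^j$, its gradient in $\vartheta$ equals $B^j(y)=B(y)+\epsilon_j\sum_\alpha\beta_\alpha(y)\omega^\alpha$. By construction,
$$\mathcal Lu^j+2y(B^j)'=0 .$$

Let $\psi_0^*(y)=1+\pi^{-1/2}\int_{-\infty}^ye^{-u^2}du$, so that $\mathcal L\psi_0^*=0$. Choose a smooth nondecreasing function $Y$ with $Y(\log\psi_0^*(y))=y$ for $|y|\le4$. Define
$$p(\theta_0,\theta_1,\theta_2)=\tilde p\big(Y(\theta_0),(\theta_1,\theta_2)\big),\qquad r(\psi)=\psi+(0,\partial_1p,\partial_2p)(\log\psi).$$
The functions $\psi^j=(\psi^*_0,u^j)$ are $n$ distinct solutions of
$$\psi''+2y\,(r(\psi))'=0,\tag{7.2}$$
and they all have the limits $(1,1,1)$ at $-\infty$ and $(2,1,1)$ at $+\infty$. On a neighbourhood of the closure of the range of $\psi^j$,
$$r(\psi)=\psi+\big(0,B^j(Y(\log\psi_0))\big).\tag{7.3}$$
There $Dr$ differs from the identity only in the last two entries of its first column. Hence $wDr$ is uniformly positive for $w=\operatorname{diag}(w_0,1,1)$ with $w_0$ large. Near the two end states, $Dr$ is the identity.

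*Step 2: Persistence.* Let $K$ be a compact box whose interior contains the closures of all the curves $\log\psi^j$. Let $K'$ be a smaller compact box with the same property, contained in the interior of $K$. Suppose that $\tilde r$ is smooth and is close to $r$ in $C^1$ on $\exp K'$, and consider (7.2) with $\tilde r$ in place of $r$.

Solutions depend continuously on their Cauchy data at $y=0$, and on $\tilde r$, on bounded intervals. While a solution stays near an end state, $\xi\cdot D\tilde r\,\xi\ge\frac12|\xi|^2$. Since $\psi''=-2yD\tilde r(\psi)\psi'$, this gives
$$|\psi'(y)|\le|\psi'(y_0)|\,e^{-(y^2-y_0^2)/2},\qquad y\ge y_0\ge1,$$
and likewise as $y\to-\infty$. Consequently, solutions whose Cauchy data are near those of $\psi^j$ are global and stay uniformly near $\psi^j$. Their derivatives have Gaussian decay. The map
$$\mathcal E_{\tilde r}:(\psi(0),\psi'(0))\mapsto(\psi(-\infty),\psi(+\infty))$$
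is continuous on a neighbourhood of these data, and it converges uniformly there to $\mathcal E_r$ as $\tilde r\to r$.

By (7.3), $\mathcal E_r$ has the form
$$\psi_i(\pm\infty)=\psi_i(0)\pm\tfrac{\sqrt\pi}2\,\psi_i'(0)+F_i^\pm\big(\psi_0(0),\psi_0'(0)\big),$$
with $F_i^\pm$ continuous and $F_0^\pm=0$. It is therefore a local homeomorphism. By Brouwer's theorem, if $\tilde r$ is close enough to $r$, the image of $\mathcal E_{\tilde r}$ near each $\psi^j$ contains one fixed ball around $((1,1,1),(2,1,1))$. Every pair of end states in this ball is thus joined by $n$ distinct solutions, along which $wD\tilde r$ is uniformly positive.

*Step 3: Realisation by a partition function.* For constants $A$ and $\Lambda$, set
$$\mathcal Q(\theta)=\tfrac12\big(Ae^{\theta_0}+e^{\theta_1}+e^{\theta_2}\big)+p(\theta)+\Lambda(\theta_0+\theta_1+\theta_2).$$
Since $p$ is convex in $(\theta_1,\theta_2)$, the Hessian of $\mathcal Q$ is positive definite on $K$ when $A$ is large. Choose $\Lambda$ so that all partial derivatives of $\mathcal Q$ are positive on $K$, and choose an integer $J>\max_K|\nabla\mathcal Q|_1$. For an integer $M$, define
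$$\mathcal Q^*(v)=\max_{\theta\in K}\big(v\cdot\theta-\mathcal Q(\theta)\big),\qquad q_M(\psi)=\sum_{l\in\mathbb N^3,\ |l|_1\le JM}e^{-M\mathcal Q^*(l/M)}\psi^l .$$

The gradient and Hessian of $M^{-1}\log q_M(e^\theta)$ are $\mathbb E[l]/M$ and $\operatorname{Cov}(l)/M$, for the law with weights $\exp M\big(\theta\cdot l/M-\mathcal Q^*(l/M)\big)$. For $\theta\in K'$, the function $v\mapsto\theta\cdot v-\mathcal Q^*(v)$ is concave. It has a unique maximum at $\nabla\mathcal Q(\theta)$, which lies in the interior of the simplex of summation. Near this point it is smooth, with Hessian $-(D^2\mathcal Q(\theta))^{-1}$ at the maximum.

By Laplace's method, $(l-M\nabla\mathcal Q(\theta))/\sqrt M$ converges to a centred Gaussian with covariance $D^2\mathcal Q(\theta)$, uniformly on $K'$. Concavity gives uniform exponential tails, so the moments converge too. Hence the gradient and Hessian of $M^{-1}\log q_M(e^\theta)$ converge to those of $\mathcal Q$, uniformly on $K'$.

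Let $D_A=\operatorname{diag}(A,1,1)$, and define
$$Z(z)=q_M(D_A^{-1}z)\exp\big(\tfrac M2(z_0+z_1+z_2)\big).$$
Its Taylor coefficients $W(k)$ are positive, so they define rates through (A1). The associated map $R$ satisfies
$$\tilde r(\psi):=D_A^{-1}\big(M^{-1}R(D_A\psi)-(\Lambda,\Lambda,\Lambda)\big)\longrightarrow\psi+D_A^{-1}\nabla p(\log\psi)$$
in $C^1(\exp K')$ as $M\to\infty$. The limit is within $C/A$ of $r$. Fix $A$, and then $M$, so large that Step 2 applies.

If $\psi$ solves (7.2) for $\tilde r$, then $z(y)=D_A\psi(\sqrt M\,y)$ solves (7.1). Positivity of $wD\tilde r$ is equivalent to positivity of $wD_A^{-2}DR$. We have thus obtained $n$ coercive solutions for an open set of end states.

*Step 4: The hypotheses on the rates.* Write $q_M(D_A^{-1}z)=\sum_lc_lz^l$ and $\mu=M/2$. With falling factorials $(k)_l$,
$$W(k)=\frac{\mu^{|k|_1}}{k!}P(k),\qquad P(k)=\sum_{|l|_1\le JM}c_l\,\mu^{-|l|_1}(k)_l .$$
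All the $c_l$ are positive, so the polynomial $P$, of degree $JM$, satisfies $P(k)\asymp(1+|k|)^{JM}$ on $\mathbb N^3$. Therefore
$$\mu\lambda_i(k)=k_i\,\frac{P(k-e_i)}{P(k)}$$
is comparable to $k_i$ and differs from $k_i$ by a bounded amount. This proves (A2).

The single-site law is the convolution of independent Poisson laws with means $\mu z_i$ and a law supported on $\{|l|_1\le JM\}$. Since $(\xi\cdot l)^2\le|l|_1\sum_i\xi_i^2l_i$, we get
$$\mu\operatorname{diag}(z)\le\chi\le(1+JM)\operatorname{diag}(\rho).$$
By (A2), $z_i\asymp\rho_i$, so (A3) holds. Finally, multiply all the rates by $\mu$. This changes only the unit of time. ∎

## 8. Failure of the Law of Large Numbers

Fix rates satisfying (A1–3) and the domain wall (1.4). Let $\mathcal Z\subset\mathbb D_\infty$ be the set of solutions of (1.2) with datum $\gamma$ which belong to $\mathcal A_T$ for every $T$. It is the projective limit of the zero sets of the rate functions in Theorem 1.2, and so it is compact. That theorem gives, for open sets $\mathcal N\supset\mathcal Z$ and open sets $\mathcal U$ meeting $\mathcal Z$,
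$$\limsup_NN^{-1}\log\mathbb P(\pi^N\notin\mathcal N)<0,\qquad\lim_NN^{-1}\log\mathbb P(\pi^N\in\mathcal U)=0 .\tag{8.1}$$

Let $\mathcal T_a$ be the continuous scaling map on $\mathbb D_\infty$ which acts on densities by $(\mathcal T_a\rho)(t,x)=\rho(a^2t,ax)$. Then $\mathcal T_a\pi^N=\pi^{aN}$ and $\mathcal T_a\mathcal Z=\mathcal Z$. A coercive solution $\sigma$ with datum $\gamma$ is a fixed point of $\mathcal T_a$. It belongs to $\mathcal Z$, because $\|\partial_x\varphi^{1/2}(\sigma_t)\|_{L^2}^2=Ct^{-1/2}$.

**Proposition 8.1 (Stability).** *Every coercive solution $\sigma\in\mathcal Z$ has a neighbourhood $\mathcal B$ in $\mathcal Z$ such that $\mathcal T_a\rho\to\sigma$ as $a\to\infty$, uniformly over $\rho\in\mathcal B$.*

*Proof.* *Step 1: A Lyapunov functional.* For $\rho\in\mathcal Z$, put $\zeta=\varphi^{1/2}(\rho)-\varphi^{1/2}(\sigma)$. On bounded time intervals, $\zeta\in L^\infty_tL^2_x$ by (2.1), and $\partial_x\zeta\in L^2_{t,x}$. We have
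$$\|\zeta_t\|_\infty^2\le2\|\zeta_t\|_{L^2}\|\partial_x\zeta_t\|_{L^2},\qquad \partial_x\big(\varphi_i(\rho)-\varphi_i(\sigma)\big)=2\zeta_i\,\partial_x\varphi_i^{1/2}(\rho)+2\varphi_i^{1/2}(\sigma)\,\partial_x\zeta_i .\tag{8.2}$$
Hence
$$U_t=\int_0^t\partial_x\big(\varphi(\rho_s)-\varphi(\sigma_s)\big)\,ds$$
is an absolutely continuous path in $L^2$. Since $\rho$ and $\sigma$ solve (1.2) with the same datum, $\partial_xU=\rho-\sigma$.

With $w$ as in Definition 7.1 and $\Gamma>0$ to be chosen, set
$$\mathcal H(t)=\mathcal H(\rho_t|\sigma_t),\qquad V_\rho(t)=t\,\mathcal H(t)+\Gamma\int U_t\cdot wU_t\,dx .$$
Let $\alpha_i=(\varphi_i(\rho)/\varphi_i(\sigma))^{1/2}-1$ and $\mathcal D(t)=\|\partial_x\alpha_t\|_{L^2}^2$. Since $\|\partial_t\sigma_t\|_\infty\le C/t$, inequality (5.3) gives
$$t\,\mathcal H'\le C\mathcal H-ct\,\mathcal D .\tag{8.3}$$

We claim the pointwise bound
$$(\rho-\sigma)\cdot w\big(\varphi(\rho)-\varphi(\sigma)\big)\ge cS(\rho|\sigma)-C|\alpha|^6 .\tag{8.4}$$
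For small $|\rho-\sigma|$, it follows from coercivity and (2.1). Otherwise Lemma 2.1 gives $|\alpha|\ge c$, and both the left side and $S(\rho|\sigma)$ are bounded in modulus by $C(1+|\rho|^2)\le C|\alpha|^6$.

By Lemma 2.1 and (2.1), $\|\alpha\|_{L^2}^2\le C\mathcal H$. Therefore
$$\int|\alpha|^6\le\|\alpha\|_\infty^4\|\alpha\|_{L^2}^2\le C\mathcal H^2\mathcal D .$$
At almost every time, $U_t$ and $\varphi(\rho_t)-\varphi(\sigma_t)$ belong to $H^1$. Integrating by parts and using (8.4), we obtain
$$\frac d{dt}\int U\cdot wU=-2\int(\rho-\sigma)\cdot w\big(\varphi(\rho)-\varphi(\sigma)\big)\le-c\mathcal H+C\mathcal H^2\mathcal D .$$
Combining this with (8.3), and fixing $\Gamma$ large, gives
$$V_\rho'\le-\big(ct-C\Gamma\mathcal H^2\big)\mathcal D .$$
For $t\ge1$ we have $\mathcal H\le V_\rho$. So there is $\delta_0>0$, independent of $\rho$, such that $V_\rho$ is nonincreasing on $[1,\infty)$ whenever $V_\rho(1)<\delta_0$.

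Let $\mathcal B=\{\rho\in\mathcal Z:V_\rho(1)<\delta_0\}$. For $\rho\in\mathcal B$ and $t\ge a^{-2}$,
$$\mathcal H\big((\mathcal T_a\rho)_t\,\big|\,\sigma_t\big)=a^{-1}\mathcal H(a^2t)\le\frac{\delta_0}{a^3t}.$$
Since $\mathcal Z$ is compact, this gives the uniform convergence.

*Step 2: $\mathcal B$ is a neighbourhood of $\sigma$.* Let $\rho^n\to\sigma$ in $\mathcal Z$. Applying (5.2) with the reference path $\bar\gamma$ gives, for every $\rho\in\mathcal Z$,
$$\mathcal H(\rho_t|\bar\gamma)+4\int_0^t\|\partial_x\varphi^{1/2}(\rho)\|_{L^2}^2=\mathcal H(\gamma|\bar\gamma)-\int_0^t\!\!\int\varphi(\rho)\cdot\partial_x^2\log\varphi(\bar\gamma).\tag{8.5}$$
For $\rho=\rho^n$ and $t\le1$, the right side is bounded, since it involves only the mass in a compact set. Thus $\partial_x\rho^n$ is bounded in $L^1_{\rm loc}([0,1]\times\mathbb R)$, and $\rho^n-\kappa_\epsilon*\rho^n$ is $O(\epsilon)$ in this space, uniformly in $n$. Since $\kappa_\epsilon*\rho^n\to\kappa_\epsilon*\sigma$ locally uniformly, we get $\rho^n\to\sigma$ in $L^1_{\rm loc}$.

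The right side of (8.5) therefore converges to its value at $\sigma$. Both terms on the left are lower semicontinuous, and (8.5) also holds for $\sigma$. Hence each term converges separately.

Convergence of the first term gives
$$\mathcal H(\rho_1^n|\sigma_1)=\mathcal H(\rho_1^n|\bar\gamma)-\mathcal H(\sigma_1|\bar\gamma)-\int(\rho_1^n-\sigma_1)\cdot\log\frac{\varphi(\sigma_1)}{\varphi(\bar\gamma)}\longrightarrow0,$$
because the logarithm decays rapidly and the local masses are uniformly bounded. Convergence of the second term gives $\partial_x\zeta^n\to0$ in $L^2([0,1]\times\mathbb R)$. Since $\zeta^n$ is bounded in $L^\infty_tL^2_x$, (8.2) implies that $U_1^n\to0$ in $L^2$. So $V_{\rho^n}(1)\to0$. ∎

*Proof of Theorem 1.3.* Take the rates and end states of Theorem 7.2, and let $\sigma$ be any of the $n$ coercive solutions. Let $\mathcal B$ be given by Proposition 8.1. Choose an open set $\mathcal U\ni\sigma$ in $\mathbb D_\infty$ with $\overline{\mathcal U}\cap\mathcal Z\subset\mathcal B$, and an integer $a\ge2$ with $\mathcal T_a\mathcal B\subset\mathcal U$. The set
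$$\mathcal N=\big(\mathbb D_\infty\setminus\overline{\mathcal U}\big)\cup\mathcal T_a^{-1}\mathcal U$$
is open and contains $\mathcal Z$. By the two estimates in (8.1), the event
$$\Omega_0=\{\pi^{N_0}\in\mathcal U\}\cap\{\pi^N\in\mathcal N\text{ for all }N\ge N_0\}$$
has probability at least $e^{-o(N_0)}-Ce^{-cN_0}$. Fix $N_0$ so large that this is positive.

If $\pi^N\in\mathcal U\cap\mathcal N$, then $\pi^{aN}\in\mathcal U$. So on $\Omega_0$ we have $\pi^{a^kN_0}\in\mathcal U$ for every $k\ge0$. By (8.1) and the Borel–Cantelli lemma, we may also assume that the distance from $\pi^N$ to $\mathcal Z$ tends to zero. The sequence $(\pi^N)$ is then relatively compact.

Let $\rho$ be a limit point of this sequence, and fix an integer $l$. Write each large $N$ as $b_Na^kN_0$ with $b_N\in[a^l,a^{l+1})$. Along a further subsequence, $b_N\to b$ and $\pi^{a^kN_0}\to\rho'\in\overline{\mathcal U}\cap\mathcal Z\subset\mathcal B$. Thus $\rho=\mathcal T_b\rho'$ with $b\ge a^l$. Since $l$ is arbitrary, Proposition 8.1 gives $\rho=\sigma$.

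Hence $\pi^N\to\sigma$ almost surely on $\Omega_0$. This applies to each of $\sigma^1,\dots,\sigma^n$, and the theorem follows. ∎
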